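# Lorenz Attractors for the Cubic Complex Ginzburg–Landau Equation Near the Schrödinger Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existence of a strange attractor is proved for the autonomous cubic complex Ginzburg–Landau equation, on a planar hexagon with Neumann condition and for an open set of coefficients. The attractor is singular hyperbolic and carries SRB measures, and every solution near it has a positive Lyapunov exponent. In the Schrödinger limit it converges, after rescaling and together with its statistics, to the classical Lorenz attractor. The spectral gap needed for a three dimensional reduction is absent. It is replaced by a normal form built on the dissipative linear operator, an energy estimate, and invariant cones.

## 1 Introduction

We study the cubic complex Ginzburg–Landau equation
$$A_t=A+(1+ib)\Delta A-(1+ic)|A|^2A, \tag{1.1}$$
where $A=A(t,\xi)$ is complex valued, $\xi$ ranges over a bounded planar domain $\Omega$, and $b,c$ are real constants. The boundary condition is $\partial_\nu A=0$. With $b=1/\epsilon$, $c=-\gamma/\epsilon$ and $t=\epsilon\tau$, the equation becomes
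$$A_\tau=i(\Delta A+\gamma|A|^2A)+\epsilon(\Delta A+A-|A|^2A).$$
For $\gamma>0$ this is a singular perturbation of the focusing nonlinear Schrödinger equation (NLS).

Equation (1.1) is a standard model of chaos in extended media [AK]. Chaotic attractors have been observed in it numerically since the 1980s [Ke, Lu]. To our knowledge, their existence has not been proved for any domain or coefficients. We prove it for a hexagon $\Omega$ and all $(b,c)$ in the open set
$$b>b_0,\qquad \Big|c+\frac{25}{16}\,b+\frac{2149}{80\,b}\Big|<\frac1{b^2}. \tag{1.2}$$
The precise statement is Theorem 3.7. The only computer-assisted ingredient is Tucker's theorem on the Lorenz equations [Tu].

The closest rigorous results concern modified equations. Turaev and Zelik [TZ] obtain space-time chaos after adding terms, one of which breaks the phase symmetry. Ovsyannikov, Turaev and Zelik [OTZ] obtain Shilnikov chaos after adding a large third order dispersion. The chaotic sets in these works, like the recent one for the Navier–Stokes equations [Ca], are not shown to attract. The idea that a Lorenz model governs (1.1) near the threshold of modulational instability is due to Malomed and Nepomnyashchy [MN] and to Clerc, Coullet and Tirapegui [CCT]. They derived such models formally on an interval.

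Our method comes from Li's work [Li] on homoclinic orbits of the damped and driven NLS. There, coordinates are centered at the circle of plane waves, with the mass as one of them. Unwanted terms are removed by a normal form computed with the full dissipative operator. Since the singular perturbation destroys the gap on the stable side of the spectrum, one relies on the gap on the unstable side. We follow this scheme, but the global object to be continued is different, because the homoclinic orbits of NLS fail the Melnikov test under Ginzburg–Landau perturbations [CLL]. We continue the whole Lorenz attractor, and use the shape of $\Omega$ to reach the classical Lorenz parameters.

Section 2 contains the local theory near the plane waves. Section 3 contains the global theory, the construction of the domain, and the main theorem.

The mean over $\Omega$ is written $\langle\cdot\rangle$, and $\|f\|_0^2=\langle|f|^2\rangle$. We write $\Lambda=-\Delta$ for the Neumann Laplacian and $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ for its eigenvalues. Constants $C$ do not depend on $\epsilon$, and $o(1)$ refers to $\epsilon\to0$.

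## 2 Local Theory

In this section we show that, near the plane waves, the evolution operator is $C^1$ close to the product of a three dimensional flow and a contraction. We assume throughout:

**(H)** $\Omega\subset\mathbb R^2$ is a bounded connected Lipschitz domain of area at most $2$, and $\lambda_2>3$. The eigenvalue $\kappa=\lambda_1$ is simple, and its eigenfunction $\phi$, normalized by $\langle\phi^2\rangle=1$, satisfies $\langle\phi^3\rangle=0$.

Recall that $\phi\in L^\infty$ and $H^1\subset L^6$. We fix $m\in\mathbb R$ and take
$$b=1/\epsilon,\qquad c=-\gamma/\epsilon,\qquad |2\gamma-\kappa-\epsilon^2m|<2\epsilon^3. \tag{2.1}$$
All estimates are uniform in such $\gamma$.

### 2.1 The Plane Wave and Its Spectrum

The circle of constants of modulus one is the orbit of the plane wave $e^{-ict}$. Modulo the symmetry $A\mapsto e^{i\theta}A$ it is a fixed point. Its eigenvalues are $-2$ and the roots of
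$$\mu^2+2(1+\lambda_j)\mu+\lambda_j(\lambda_j+2)+\epsilon^{-2}\lambda_j(\lambda_j-2\gamma)=0,\qquad j\ge1 .$$
By (2.1), the two roots with $j=1$ stay bounded as $\epsilon\to0$. Thus there are three slow modes. For $j\ge2$ the roots have real part $-(1+\lambda_j)$ and imaginary part of order $1/\epsilon$. These fast modes oscillate rapidly, but their damping does not grow as $\epsilon\to0$.

### 2.2 Change of Coordinates

If $\langle A\rangle\neq0$, write
$$A=e^{i\theta}(1+p+iq),\qquad \langle p\rangle>-1,\quad\langle q\rangle=0,$$
with $p,q$ real. Then $(p,q)$ are coordinates modulo phase. Put $P=2p+p^2+q^2$ and $\theta'=\gamma/\epsilon+\vartheta$. Equation (1.1) becomes
$$\begin{aligned}
p_t&=-\Lambda p+\epsilon^{-1}\Lambda q-(1+p)P-q(\epsilon^{-1}\gamma P-\vartheta),\\
q_t&=-\Lambda q-\epsilon^{-1}\Lambda p-qP+(1+p)(\epsilon^{-1}\gamma P-\vartheta),
\end{aligned} \tag{2.2}$$
and $\langle q_t\rangle=0$ gives
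$$\vartheta=\frac{\langle\epsilon^{-1}\gamma(1+p)P-qP\rangle}{1+\langle p\rangle}.$$

Let $\Pi$ be the orthogonal projection onto $\{1,\phi\}^\perp$. By (H), the function $f=\phi^2-1$ lies in its range. Define
$$\psi=\tfrac{3\kappa}{2}(\Lambda-\kappa)^{-1}f,\qquad g=2-\tfrac12\langle f^2\rangle-3\langle f\psi\rangle . \tag{2.3}$$
We call $g$ the *shape coefficient* of $\Omega$. It is invariant under dilations. Now set
$$p=\epsilon x\phi+\epsilon^2(n+x^2\psi+U),\qquad q=\epsilon^2(y\phi+V),\qquad z=-2n-x^2,$$
where $x,y,n\in\mathbb R$, $U=\Pi U$ and $V=\Pi V$. The variable $z$ measures the mass, since $\langle|A|^2\rangle=1-\epsilon^2z+O(\epsilon^4)$.

Write $u=(x,y,z)$ and $W=(U,V)$. Let $\mathcal H^0$, $\mathcal H^1$, $\mathcal H^2$ be the spaces of such pairs $W$ with entries in $L^2$, $H^1$, $D(\Lambda)$. On $\mathcal H^1$ we use the equivalent norm
$$\|W\|^2=\langle U(\Lambda-\kappa)U\rangle+\langle V\Lambda V\rangle .$$
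In the differential equations below, $O(\epsilon^k)$ denotes a smooth map of $(u,W)\in\mathbb R^3\times\mathcal H^1$ with scalar or $L^2$ components. On bounded sets, this map and each of its derivatives are bounded by $C\epsilon^k$.

**Lemma 2.1.** *In these coordinates,*
$$u'=F(u)+x\,\ell(W)e_2+O(\epsilon),\qquad W_t=L_\epsilon W+xBW+G(u)+O(\epsilon). \tag{2.4}$$
*Here $e_2=(0,1,0)$, $\ell(W)=3\kappa\langle\phi^2U\rangle$, $G$ is a polynomial with coefficients in $\mathcal H^0$, and*
$$\begin{aligned}
F(u)&=\big(\kappa y-(\kappa+2)x,\ \ mx-\kappa y-\kappa xz-\kappa gx^3,\ \ -2z+2(\kappa+4)x^2\big),\\
L_\epsilon W&=\big(\epsilon^{-1}\Lambda V-(\Lambda+2)U,\ \ -\epsilon^{-1}(\Lambda-\kappa)U-\Lambda V\big),\\
BW&=\kappa\big(-\Pi(\phi V),\ 3\Pi(\phi U)\big).
\end{aligned}$$

*Proof.* Put $\hat U=x^2\psi+U$. Cubic polynomials are smooth maps from $H^1$ to $L^2$, so
$$\begin{aligned}
(1+p)P&=2\epsilon x\phi+\epsilon^2(2n+2\hat U+3x^2\phi^2)+\epsilon^3\big(6x\phi(n+\hat U)+x^3\phi^3\big)+O(\epsilon^4),\\
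qP&=2\epsilon^3x\phi(y\phi+V)+O(\epsilon^4).
\end{aligned}$$
The $\epsilon^3$ term in the first line has zero mean. Hence $\vartheta=\epsilon\gamma(2n+3x^2)+O(\epsilon^3)$. Dividing (2.2) by $\epsilon^2$ and using (2.1), we get
$$\begin{aligned}
\epsilon^{-1}x'\phi+(n+\hat U)_t={}&\epsilon^{-1}\big[(\kappa y-(\kappa+2)x)\phi+\Lambda V\big]-(\Lambda+2)\hat U\\
&-2n-3x^2\phi^2-\kappa x\phi(y\phi+V)+O(\epsilon),\\
y'\phi+V_t={}&(mx-\kappa y)\phi-\Lambda V+\epsilon^{-1}\big[\tfrac{3\kappa}2x^2f-(\Lambda-\kappa)\hat U\big]\\
&+\kappa\big[2xn\phi+3x\phi\hat U+\tfrac12x^3(\phi^3-3\phi)\big]+O(\epsilon).
\end{aligned}$$
All terms containing $\Lambda$ have been kept exactly. By (2.3), the first square bracket in the second equation equals $-(\Lambda-\kappa)U$. Projecting onto $\phi$ and $1$ gives
$$\begin{aligned}
x'&=\kappa y-(\kappa+2)x+O(\epsilon),\\
n'&=-2n-3x^2-\kappa xy+O(\epsilon),\\
y'&=mx-\kappa y+2\kappa xn+\kappa x^3\big(3\langle f\psi\rangle+\tfrac12\langle f^2\rangle-1\big)+x\ell(W)+O(\epsilon).
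\end{aligned}$$
With $2n=-z-x^2$ this is the equation for $u$. Applying $\Pi$ gives the equation for $W$, with
$$G=\big(-x^2(\Lambda+2)\psi-(3x^2+\kappa xy)f-2xF_1(u)\psi,\ \ \kappa x^3\Pi(3\phi\psi+\tfrac12\phi^3)\big).\qquad\square$$

### 2.3 Normal Form Transformation

The couplings $x\ell(W)$ and $G(u)$ in (2.4) are of order one. We remove them, and at the same time separate the fast modes into two groups.

Fix a closed ball $\mathbf B\subset\mathbb R^3$ and a smooth compactly supported function $\chi$ equal to $1$ near $\mathbf B$. Let $\Phi_t$ be the flow of $\chi F$. By Weyl's law, $\lambda_j/j\to4\pi/|\Omega|>6$. We can therefore fix $N\ge2$ with
$$\lambda_N>\operatorname{Lip}(\chi F),\qquad \lambda_{N+1}>\lambda_N+6. \tag{2.5}$$
Let $\Pi^-$ and $\Pi^+$ project onto the modes $2\le j\le N$ and $j>N$. Put $W^\pm=\Pi^\pm W$ and $B^\pm=\Pi^\pm B\Pi^\pm$.

**Lemma 2.2.** *On any ball in $\mathbb R^3\times\mathcal H^1$ and for small $\epsilon$, there is a change of variables, within $O(\epsilon)$ of the identity in every $C^k$ norm, that transforms (2.4) into*
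$$u'=F(u)+O(\epsilon),\qquad W^\pm_t=L_\epsilon W^\pm+xB^\pm W^\pm+O(\epsilon). \tag{2.6}$$

*Proof.* On the mode with eigenvalue $\lambda\ge\lambda_2$, the operator $\zeta-\epsilon L_\epsilon$ is the matrix
$$\begin{pmatrix}\zeta+\epsilon(\lambda+2)&-\lambda\\ \lambda-\kappa&\zeta+\epsilon\lambda\end{pmatrix}.$$
For bounded $\zeta$ its determinant is $\zeta^2+\lambda(\lambda-\kappa)+O(\epsilon\lambda^2)$. Let $\Gamma$ be a circle about $0$ whose squared radius lies strictly between $\lambda_N(\lambda_N-\kappa)$ and $\lambda_{N+1}(\lambda_{N+1}-\kappa)$.

For $\zeta\in\Gamma\cup\{0\}$ the determinant has modulus at least $\lambda^2/C$. Hence $R(\zeta)=(\zeta-\epsilon L_\epsilon)^{-1}$ is uniformly bounded from $\mathcal H^0$ to $\mathcal H^2$. Moreover $\frac1{2\pi i}\oint_\Gamma R\,d\zeta=\Pi^-$. It follows that $L_\epsilon^{-1}$ and the real operator
$$K=\frac{\epsilon}{2\pi i}\oint_\Gamma\big(\Pi^-RBR\,\Pi^+-\Pi^+RBR\,\Pi^-\big)\,d\zeta$$
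have norms at most $C\epsilon$ from $\mathcal H^0$ to $\mathcal H^2$. From $[\epsilon L_\epsilon,RBR]=RB-BR$ we obtain
$$L_\epsilon K-KL_\epsilon=B-B^--B^+ .$$
Define
$$\tilde u=u-x\,\ell(L_\epsilon^{-1}W)e_2,\qquad \tilde W=W+L_\epsilon^{-1}G(u)+xKW .$$
This map is within $O(\epsilon)$ of the identity, and so is its inverse. When the corrections are differentiated along (2.4), every contribution is $O(\epsilon)$ except those from the term $L_\epsilon W$ in $W_t$. Therefore
$$\begin{aligned}
\tilde u'&=F(u)+x\ell(W)e_2-x\ell(W)e_2+O(\epsilon),\\
\tilde W_t&=L_\epsilon W+G(u)+xBW+xKL_\epsilon W+O(\epsilon)\\
&=L_\epsilon\tilde W+x(B^-+B^+)W+O(\epsilon).
\end{aligned}$$
Replacing $(u,W)$ by $(\tilde u,\tilde W)$ in the remaining terms costs $O(\epsilon)$. We drop the tildes. $\square$

**Remark.** As in [Li], the homological equations are solved with $L_\epsilon$ itself rather than with its conservative part. Thus no term containing $\Lambda$ is left in the remainders.

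### 2.4 The Singular Limit

#### 2.4.1 An Energy Estimate

The terms $xB^\pm W^\pm$ are not small, and resonances between modes may prevent their removal. They are harmless because they are Hamiltonian. Put $\rho^-=3$ and $\rho^+=\lambda_{N+1}-1$.

**Lemma 2.3.** *Let $a(t)$ be real with $|a|+|a'|\le C$, and let*
$$W^\pm_t=L_\epsilon W^\pm+aB^\pm W^\pm+\mathcal R^\pm .$$
*For small $\epsilon$ and $t\ge0$,*
$$\|W^\pm(t)\|\le2e^{-\rho^\pm t}\|W^\pm(0)\|+C\sup_{[0,t]}\|\mathcal R^\pm\|_0 .$$
*If $\mathcal R^-=0$, then also $\|W^-(t)\|\ge\frac12e^{-(\lambda_N+3)t}\|W^-(0)\|$.*

*Proof.* Fix a sign and write $W^\pm=(U,V)$. The operators
$$Q_1=\Lambda-\kappa-3\epsilon\kappa a\,\Pi^\pm\phi\,\Pi^\pm,\qquad Q_2=\Lambda-\epsilon\kappa a\,\Pi^\pm\phi\,\Pi^\pm$$
are symmetric, and the equation reads
$$U_t=\epsilon^{-1}Q_2V-(\Lambda+2)U+\mathcal R_1,\qquad V_t=-\epsilon^{-1}Q_1U-\Lambda V+\mathcal R_2 .$$
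Let
$$E=\langle UQ_1U\rangle+\langle VQ_2V\rangle,\qquad \mathcal D=\langle(\Lambda-\kappa)U\cdot(\Lambda+2)U\rangle+\|\Lambda V\|_0^2 .$$
Then $E=(1+O(\epsilon))\|W^\pm\|^2$. In $E'$ the two terms of order $\epsilon^{-1}$ cancel exactly. Since $\phi$, $a$ and $a'$ are bounded,
$$|E'+2\mathcal D|\le C\epsilon\mathcal D+C\mathcal D^{1/2}\|\mathcal R^\pm\|_0 .$$
The computation is justified by Galerkin approximation.

On the lower group of modes, $\lambda_2\|W^-\|^2\le\mathcal D\le(\lambda_N+2)\|W^-\|^2$. On the upper group, $\mathcal D\ge\lambda_{N+1}\|W^+\|^2$. As $\lambda_2>3$, Young's inequality gives $E'\le-2\rho^\pm E+C\|\mathcal R^\pm\|_0^2$. On the lower group without forcing we also have $E'\ge-2(\lambda_N+3)E$. Integration finishes the proof. $\square$

#### 2.4.2 The Modified Equations

Choose a smooth function $\chi_\epsilon$ of $\|W^-\|$ that equals $1$ for $\|W^-\|\le\epsilon^{1/3}$, vanishes for $\|W^-\|\ge\epsilon^{1/4}$, and satisfies
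$$\|W^-\|\,\|D\chi_\epsilon\|\le C/|\ln\epsilon| .$$
A fixed cut-off function of $\ln\|W^-\|/\ln\epsilon$ will do. Multiply the remainders in (2.6) by $\chi(u)$ and by a fixed cut-off in $\|W\|^2$, equal to $1$ near $0$, so that their bounds become global. We consider
$$u'=\chi F(u)+O(\epsilon),\qquad W^\pm_t=L_\epsilon W^\pm+a^\pm B^\pm W^\pm+O(\epsilon), \tag{2.7}$$
where $a^+=\chi(u)x$ and $a^-=\chi(u)x\,\chi_\epsilon(W^-)$. This system coincides with (2.6) on $\mathbf B\times\{\|W\|\le\epsilon^{1/3}\}$.

The operator $L_\epsilon$ is sectorial with compact resolvent. Hence (2.7) generates a semiflow $S_t$ on $\mathbb R^3\times\mathcal H^1$, and for $t>0$ the map $S_t$ is smooth and compact [He]. We write $w=(u,W)$ and
$$\Sigma=\{w:\ \|W^+\|\le\epsilon^{1/3}\}.$$

#### 2.4.3 Statement of the Approximation Theorem

**Theorem 2.4.** *Fix $T_0>0$. Uniformly for $w\in\Sigma$ and $0\le t\le T_0$, the solution $S_tw=(u(t),W(t))$ satisfies*
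$$|u(t)-\Phi_t(u)|\le C\epsilon,\qquad\|W^\pm(t)\|\le2e^{-\rho^\pm t}\|W^\pm\|+C\epsilon, \tag{2.8}$$
*and, in operator norm,*
$$DS_t(w)=\operatorname{diag}\big(D\Phi_t(u),M^-,M^+\big)+o(1). \tag{2.9}$$
*The operators $M^\pm=M^\pm(t,w,\epsilon)$ obey $\|M^\pm\|\le2e^{-\rho^\pm t}$ and $\|(M^-)^{-1}\|\le2e^{(\lambda_N+3)t}$.*

#### 2.4.4 Proof of the Approximation Theorem

The first estimate in (2.8) is Gronwall's inequality. Next, $a^+$ and its time derivative are bounded. The $\epsilon^{-1}$ part of $L_\epsilon$ is skew for $\|\cdot\|$, so
$$\Big|\frac d{dt}\|W^-\|\Big|\le C\|W^-\|+C\epsilon .$$
Thus $a^-$ and its time derivative are bounded too. Lemma 2.3 gives the second estimate.

A solution $(\delta u,\delta W)$ of the variational equation satisfies
$$\delta u'=D(\chi F)(\Phi_tu)\,\delta u+\mathcal R^0,\qquad \delta W^\pm_t=(L_\epsilon+a^\pm B^\pm)\,\delta W^\pm+\mathcal R^\pm .$$
The forcing consists of $(\delta a^\pm)B^\pm W^\pm$ and of terms bounded by $C\epsilon(|\delta u|+\|\delta W\|)$. By (2.8) and the choice of $\chi_\epsilon$,
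$$|\delta a^+|\,\|W^+\|\le C\epsilon^{1/3}|\delta u|,\qquad |\delta a^-|\,\|W^-\|\le C\epsilon^{1/4}|\delta u|+\frac{C\|\delta W^-\|}{|\ln\epsilon|}.$$
So the forcing is $o(1)(|\delta u|+\|\delta W\|)$ in $\mathbb R^3\times\mathcal H^0$. Lemma 2.3 and Gronwall's inequality first bound $\sup_{[0,T_0]}(|\delta u|+\|\delta W\|)$ by $C$ times its initial value. Applied to the difference from the unforced solution, they then give (2.9), where $M^\pm$ are the evolution operators of $L_\epsilon+a^\pm B^\pm$. $\square$

**Remark.** The operators $M^\pm$ rotate at frequency $1/\epsilon$ and have no limit as $\epsilon\to0$. Persistence theorems for $C^1$ small perturbations of a fixed flow therefore do not apply. We shall use only the bounds on $M^\pm$.

### 2.5 A Finite Dimensional Invariant Manifold

**Theorem 2.5.** *For small $\epsilon$, the points of $\Sigma$ that have a backward $S_1$-orbit in $\Sigma$ form the graph $\mathcal M$ of a function $W^+=H(u,W^-)$. The function $H$ is $C^{1+\alpha}$ for some $\alpha>0$, and $\|H\|+\|DH\|=o(1)$. The manifold $\mathcal M$ is invariant and attracts $\Sigma$ exponentially. On it, $S_t$ is the flow of a $C^{1+\alpha}$ vector field.*

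*Proof.* We use Hadamard's graph transform theorem in the following standard form (see [HPS]). Let a map with bounded Lipschitz derivative send the product of a finite dimensional space and a closed Hilbert ball into itself. Suppose that the inverse of the first diagonal block of the derivative is bounded by $K_1$, and the second diagonal block by $K_2$, where $K_2<1$ and $K_1K_2<1$. Suppose also that the off-diagonal blocks are small in terms of $K_1,K_2$. Then the points with backward orbits form an exponentially attracting $C^{1+\alpha}$ graph over the first factor. Its slope tends to zero with the off-diagonal blocks.

By (2.8), $S_1\Sigma\subset\Sigma$. For fixed $\epsilon$, the nonlinear terms of (2.7) have bounded first and second derivatives along orbits from $\Sigma$, so $DS_1$ is bounded and Lipschitz. By (2.5) and (2.9) we may take
$$K_1=2e^{\lambda_N+3}+o(1),\qquad K_2=2e^{-\lambda_N-5}+o(1),$$
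and the off-diagonal blocks are $o(1)$. Since $4e^{-2}<1$, the theorem applies.

By (2.8), an orbit that has a backward $S_1$-orbit in $\Sigma$ satisfies $\|W^+\|\le C\epsilon$ at all times. Hence $\|H\|\le C\epsilon$, and $\mathcal M$ is invariant under every $S_t$. The vector field is obtained by substituting $W^+=H(u,W^-)$ into the equations for $u$ and $W^-$. $\square$

## 3 Global Theory

We now pass from finite time estimates to statements for all time. Besides (H), we assume
$$\kappa=\frac{25}8,\qquad g=\frac{57}{52},\qquad m=\frac{2149}{40}. \tag{3.1}$$
Then (2.1) is the second condition in (1.2). After identifying $F$ with the Lorenz vector field, we proceed in three steps.

*Step 1.* Construct a trapping region and an area expanding cone field on it.

*Step 2.* Measure sets of initial data inside two dimensional disks, and so determine the entropy bound and the statistics.

*Step 3.* Find a domain that satisfies (H) and (3.1).

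### 3.1 The Lorenz Flow

Eliminating $y$ from $u'=F(u)$ gives
$$x''+2(\kappa+1)x'=\kappa(m-\kappa-2)x-\kappa^2x(z+gx^2).$$
Let a dot denote the derivative in the time $3t/4$. Under (3.1),
$$\ddot x+11\dot x=270x-\big(\tfrac{25}6\big)^2x(z+gx^2),\qquad\dot z=-\tfrac83z+19x^2 .$$
Make the polynomial change of coordinates
$$X=\tfrac{25}6\sqrt{2g}\,x,\qquad Y=X+\tfrac1{10}\dot X,\qquad Z=\tfrac1{10}\big(\tfrac{25}6\big)^2(z+gx^2).$$
Since $19/(2g)=26/3=10-4/3$, we obtain the classical Lorenz equations
$$\dot X=10(Y-X),\qquad\dot Y=28X-Y-XZ,\qquad\dot Z=XY-\tfrac83Z .$$

A compact invariant set is called *singular hyperbolic* if its equilibria are hyperbolic and it has a continuous invariant splitting $E^s\oplus E^c$, with $\dim E^c=2$, with the following properties. The bundle $E^s$ is uniformly contracted and is dominated by $E^c$, and area in $E^c$ grows at a uniform exponential rate.

We quote the following result, transferred to the coordinates $u$.

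**Theorem** (Tucker [Tu]; see also [MPP, APPV]). *The vector field $F$ has a compact, asymptotically stable, transitive, singular hyperbolic set $\mathcal L$, whose only equilibrium is the origin. The set $\mathcal L$ carries a unique SRB measure $\nu_L$, and the support of $\nu_L$ is $\mathcal L$.*

Choose the ball $\mathbf B$ with $\mathcal L$ in its interior. For an invertible linear map $M$, write $\mathfrak m(M)=\|M^{-1}\|^{-1}$.

**Lemma 3.1.** *There is $T>0$ such that, on $\mathcal L$,*
$$\max\{\|D\Phi_T|_{E^s}\|,\,2e^{-3T}\}\le\tfrac14\min\{1,\mathfrak m(D\Phi_T|_{E^c})\},\qquad|\det D\Phi_T|_{E^c}|\ge5. \tag{3.2}$$

*Proof.* Only the comparison of $e^{-3T}$ with $\mathfrak m(D\Phi_T|_{E^c})$ needs an argument. At the origin the eigenvalues are $-2$ and the roots of $\mu^2+\frac{33}4\mu-\frac{1215}8$, which are $8.87\ldots$ and $-17.12\ldots$. The least exponent in $E^c$ is thus $-2$.

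For any other ergodic measure, the flow direction gives a zero exponent, which must belong to $E^c$. The second exponent in $E^c$ is then positive, by area expansion.

The uniform growth rate of a continuous subadditive cocycle over a compact set is the supremum of its rates over ergodic measures [Sc]. Applying this to $\ln\|(D\Phi_t|_{E^c})^{-1}\|$, we get $\mathfrak m(D\Phi_t|_{E^c})\ge e^{-5t/2}$ for large $t$. $\square$

Fix this $T$ and put $j=\ln|\det D\Phi_T|_{E^c}|$. Extend $E^s$, $E^c$ and $j$ continuously to a neighborhood of $\mathcal L$. For a probability measure $\nu$, let $\bar\nu=T^{-1}\int_0^T(\Phi_t)_*\nu\,dt$.

**Lemma 3.2.** *If $\nu$ is a $\Phi_T$-invariant probability measure on $\mathcal L$ and $\bar\nu\ne\nu_L$, then $h_\nu(\Phi_T)<\int j\,d\nu$.*

*Proof.* Both sides are unchanged when $\nu$ is replaced by $(\Phi_t)_*\nu$, hence also when it is replaced by $\bar\nu$. By ergodic decomposition it suffices to consider measures that are ergodic for the flow.

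For the point mass at the origin the inequality is strict. For any other ergodic measure, $\int j$ is the unique positive exponent of $\Phi_T$. Ruelle's inequality gives $h\le\int j$. By the theorem of Ledrappier and Young [LY], equality holds only for an SRB measure, that is, only for $\nu_L$. $\square$

### 3.2 Cone Analysis

The set $\mathcal L$ has arbitrarily small open neighborhoods $\mathcal N$ with $\Phi_t(\overline{\mathcal N})\subset\mathcal N$ for $t>0$. Put
$$\mathcal U=\mathcal N\times\{\|W\|<\sqrt\epsilon\}.$$
For each such $\mathcal N$ and small $\epsilon$, (2.8) and (3.2) give $S_t\overline{\mathcal U}\subset\mathcal U$ for $T\le t\le2T$, hence for all $t\ge T$. We let $\mathcal N=\mathcal N_\epsilon$ shrink to $\mathcal L$ so slowly that this inclusion remains true.

Orbits from $\mathcal U$ stay in $\mathbf B\times\{\|W\|\le3\sqrt\epsilon\}$. They are therefore orbits of (1.1) modulo phase. Since $S_t$ is compact, the $\omega$-limit set $\mathcal A$ of $\mathcal U$ is a compact invariant subset of $\mathcal U$ that attracts $\mathcal U$. By Theorem 2.5, $\mathcal A\subset\mathcal M$. In particular, $S_t$ is invertible on $\mathcal A$.

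Let $\Psi=S_T$. Decompose a tangent vector at $w=(u,W)$ as $v^c+v^s$, with $v^c\in E^c(u)\times\{0\}$ and $v^s\in E^s(u)\times\mathcal H^1$. Define the cones
$$\mathcal C_a(u)=\{\|v^s\|\le a|v^c|\}.$$
By (2.9) and (3.2), the blocks of $D\Psi$ for this decomposition satisfy, uniformly on $\mathcal U$,
$$\|D^{ss}\|\le\tfrac13\min\{1,\mathfrak m(D^{cc})\},\qquad\mathfrak m(D^{cc})\ge1/C,\qquad\|D^{sc}\|+\|D^{cs}\|=o(1). \tag{3.3}$$
Also $\ln|\det D^{cc}|=j(u)+o(1)$. Consequently there are numbers $a_\epsilon\to0$ such that
$$D\Psi\,\mathcal C_a\subset\mathcal C_{a/2}\qquad(a_\epsilon\le a\le1). \tag{3.4}$$
We choose them so that $\|DH\|=o(a_\epsilon)$. On any plane contained in $\mathcal C_{a_\epsilon}(u)$, the map $D\Psi$ multiplies area by
$$e^{j(u)+o(1)}\ge4. \tag{3.5}$$

**Proposition 3.3.** *For small $\epsilon$, the set $\mathcal A$ is singular hyperbolic, both in the full phase space and in $\mathcal M$. Every $w\in\mathcal U$ satisfies*
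$$\liminf_{t\to\infty}t^{-1}\ln\|DS_t(w)\|\ge T^{-1}\ln2 .$$

*Proof.* Represent planes in $\mathcal C_1$ as graphs $v^s=\mathsf Pv^c$. Then $D\Psi$ acts by
$$\mathsf P\mapsto(D^{sc}+D^{ss}\mathsf P)(D^{cc}+D^{cs}\mathsf P)^{-1}.$$
Similarly, graphs $v^c=\mathsf Qv^s$ are pulled back by
$$\mathsf Q\mapsto(D^{cc}-\mathsf QD^{sc})^{-1}(\mathsf QD^{ss}-D^{cs}).$$
Only two dimensional blocks are inverted here. By (3.3), both operations are contractions on continuous sections over $\mathcal A$ of norm at most one. Their fixed points have norm $o(1)$, and define complementary bundles $E^c_\epsilon$ and $E^s_\epsilon$.

Contraction and domination follow from (3.3), and area expansion from (3.5). A dominated splitting with given dimension is unique and $S_t$ commutes with $\Psi$, so the splitting is invariant under all $S_t$.

The iteration for $\mathsf P$ may be started from planes tangent to $\mathcal M$. Hence $E^c_\epsilon\subset T\mathcal M$, and $T\mathcal M=E^c_\epsilon\oplus(E^s_\epsilon\cap T\mathcal M)$ over $\mathcal A$.

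At an equilibrium in $\mathcal A$ we have $F(u)=O(\epsilon)$ and $u\in\mathcal N_\epsilon$, so $u=o(1)$. There $D\Psi=\operatorname{diag}(D\Phi_T(0),M)+o(1)$ with $\|M\|\le1/4$. This operator has no spectrum on the unit circle.

Finally, (3.4) and (3.5) show that $D\Psi^n(w)$ expands the area of some plane by at least $4^n$. Thus $\|D\Psi^n(w)\|\ge2^n$. Intermediate times are covered by the boundedness of $DS_t$ for $0\le t\le T$. $\square$

### 3.3 Measurement of Typical Orbits

Call a compact embedded $C^1$ two dimensional disk $D\subset\mathcal U$ *admissible* if its tangent planes lie in $\mathcal C_{a_\epsilon}$, and $w'-w\in\mathcal C_1(u)$ for all $w=(u,W)$ and $w'$ in $D$.

Each slice $\mathcal N\times\{W_0\}$ of $\mathcal U$ is locally foliated by small parallel flat admissible disks. Likewise, $\mathcal M\cap\mathcal U$ is locally foliated by admissible disks, obtained by lifting parallel flat disks to the graph of $H$. Let $\mathcal J_n$ denote the area Jacobian of $\Psi^n|_D$.

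**Lemma 3.4.** *There are $r,C>0$ with the following property for small $\epsilon$. Let $D$ be admissible, and let $D'\subset D$ be a Borel set such that the $u$-projection of $\Psi^iD'$ has diameter at most $r$ for $0\le i\le n$. Then $\int_{D'}\mathcal J_n\le C$.*

*Proof.* Take two points of $\Psi^iD'$, and let $u$ be the projection of the first. The difference of their images is obtained by applying to their difference the average of $D\Psi$ over the segment between them. By (2.9), this average equals
$$\operatorname{diag}(D\Phi_T(u),M)+O(r)+o(1),\qquad\|M\|\le2e^{-3T}.$$
For small fixed $r$, it maps nonzero vectors of $\mathcal C_1$ to nonzero vectors of $\mathcal C_1$, by (3.2). By induction, distinct points of $D'$ have images under $\Psi^n$ that differ by a nonzero vector in $\mathcal C_1$.

Fix $u_*$ in the $u$-projection of $\Psi^nD'$. If $r$ is small, all these differences lie in $\mathcal C_2(u_*)$. So do the tangent planes of $\Psi^nD$ at the points of $\Psi^nD'$. Let $\pi$ be the projection $v\mapsto v^c$ at $u_*$. Then $\pi\circ\Psi^n$ is injective on $D'$, and its Jacobian there is at least $\mathcal J_n/C$. Its image is a planar set of diameter at most $Cr$. The change of variables formula gives the claim. $\square$

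By (3.5), such a set $D'$ has area at most $C4^{-n}$. A maximal $(n+1,r/2)$-separated subset of $D$ therefore has at least $4^n\operatorname{area}(D)/C$ points. The set $\mathcal A\cup\bigcup_{n\ge0}\Psi^nD$ is compact and forward invariant, and all its invariant measures live on $\mathcal A$. The variational principle yields
$$h_{\rm top}(S_1|_{\mathcal A})\ge T^{-1}\ln4. \tag{3.6}$$

We turn to the time averages
$$\mathbf e_t(w)=\frac1t\int_0^t\delta_{u(s)}\,ds .$$
Let $d$ be the bounded Lipschitz distance between probability measures on $\mathbb R^3$. The next proof adapts the entropy method for empirical measures, as in [CYZ], to a family with a singular limit.

**Proposition 3.5.** *For each $\eta>0$ and all sufficiently small $\epsilon$, almost every point $w$ of every admissible disk satisfies*
$$\limsup_{t\to\infty}d(\mathbf e_t(w),\nu_L)\le2\eta .$$

*Proof.* Put $u_i=u(iT)$ and $\hat{\mathbf e}_n(w)=n^{-1}\sum_{i<n}\delta_{u_i}$. By (2.8),
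$$u_{i+1}=\Phi_T(u_i)+O(\epsilon). \tag{3.7}$$
Let $\nu$ be $\Phi_T$-invariant on $\mathcal L$, with $\bar\nu\neq\nu_L$. Write $h=h_\nu(\Phi_T)$ and $4\delta=\int j\,d\nu-h$. By Lemma 3.2, $\delta>0$. We claim that $\nu$ has an open neighborhood $O_\nu$ such that, for small $\epsilon$ and every admissible $D$,
$$\operatorname{area}\{w\in D:\hat{\mathbf e}_n(w)\in O_\nu\}\le C_\nu e^{-\delta n}. \tag{3.8}$$

Choose a finite partition $\mathcal P$ of $\mathbf B$ into sets of diameter less than $r$ with $\nu$-null boundaries. For a word $\omega\in\mathcal P^k$, let $[\omega]$ be its cylinder under $\Phi_T$. The entropy of $\mathcal P$ under $\Phi_T$ is at most $h$. So there are $k$ and a strictly positive probability vector $(\mathsf p_\omega)$ with
$$-\sum_\omega\nu([\omega])\ln\mathsf p_\omega<k(h+\delta).$$

Let $\omega_i$ be the word that records the cells of $u_i,\dots,u_{i+k-1}$. By (3.7), $u_i\in[\omega_i]$ unless one of the points $\Phi_T^lu_i$, $0\le l<k$, is within $C_k\epsilon$ of a cell boundary. The boundaries and their preimages are $\nu$-null. Hence, if $O_\nu$ and $\epsilon$ are small, the condition $\hat{\mathbf e}_n(w)\in O_\nu$ implies
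$$-\sum_{i<n}\ln\mathsf p_{\omega_i}\le nk(h+2\delta),\qquad\mathcal J_n(w)\ge e^{n(h+3\delta)} .$$
The second inequality uses (3.5).

By the first inequality, there is a residue class of $i$ modulo $k$ over which the product of the $\mathsf p_{\omega_i}$ is at least $e^{-n(h+2\delta)}$. For a given class, these products sum to one over all choices of the words. So at most $e^{n(h+2\delta)}$ choices are possible. The words of one class determine all but $2k$ letters of the itinerary of $u_0,\dots,u_{n+k-1}$. Thus at most $k|\mathcal P|^{2k}e^{n(h+2\delta)}$ itineraries occur. By Lemma 3.4, each contributes area at most $Ce^{-n(h+3\delta)}$ to the set in (3.8). This proves (3.8).

Now let $O_0=\{\nu:d(\bar\nu,\nu_L)<\eta\}$. By compactness, $O_0$ and finitely many of the $O_\nu$ cover all $\Phi_T$-invariant probability measures on $\mathcal L$. For small $\epsilon$, their union contains every limit point of $\hat{\mathbf e}_n(w)$, for every $w\in\mathcal U$. Otherwise, letting $\epsilon\to0$ and using (3.7), we would find an invariant measure on $\mathcal L$ outside this open union.

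By (3.8) and the Borel–Cantelli lemma, for almost every $w\in D$ no limit point lies in one of the selected $O_\nu$. All limit points therefore lie in $O_0$. Finally, for $nT\le t<(n+1)T$, (2.8) gives
$$d\big(\mathbf e_t(w),\overline{\hat{\mathbf e}_n(w)}\big)\le C(\epsilon+1/n).\qquad\square$$

### 3.4 Evaluation of the Shape Coefficient

For $0<s\le1$ let
$$\Omega_s=\{\xi:\ |\xi_1|<1,\ \ 2|\xi_2|<\beta_s(\xi_1)\},\qquad\beta_s(\xi_1)=s+(1-s)|\xi_1| .$$
Thus $\Omega_1$ is a $2\times1$ rectangle. For $s<1$, $\Omega_s$ is a hexagon with a waist of width $s$.

**Lemma 3.6.** *For some $s\in(0,1)$, a dilate of $\Omega_s$ satisfies (H), with $\kappa=25/8$ and $g=57/52$.*

*Proof.* Cut $\Omega_s$ along $\xi_1=0$. Each half is convex, with diameter at most $\sqrt2$. The first positive Neumann eigenvalue of a convex planar domain is at least $\pi^2/\mathrm{diam}^2$ [PW]. Neumann bracketing therefore gives $\lambda_2\ge\pi^2/2$.

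Since $\beta_s$ is nondecreasing on $[0,1]$, we have $\int_0^1\beta_s\cos\pi\xi_1\,d\xi_1\le0$. The odd function $\sin(\pi\xi_1/2)$ thus has Rayleigh quotient at most $\pi^2/4$. It follows that $\kappa\le\pi^2/4<\lambda_2$ and that $\phi$ is odd in $\xi_1$. In particular, $\kappa$ is simple and $\langle\phi^3\rangle=0$.

Pull back to $\Omega_1$ by $(\xi_1,\xi_2)\mapsto(\xi_1,\beta_s(\xi_1)\xi_2)$. The coefficients of the Dirichlet form and of the measure depend continuously on $s$ in $L^\infty$. Hence $\kappa$, the eigenfunction $\phi\in H^1$, and the reduced resolvent at $\kappa$ are continuous in $s$. So is $g$.

For $s=1$ we have $\phi=\sqrt2\sin(\pi\xi_1/2)$, $f=-\cos\pi\xi_1$ and $\Lambda f=4\kappa f$. Therefore $\psi=f/2$ and
$$g=2-\tfrac14-\tfrac34=1<\tfrac{57}{52}.$$

For general $s$, test $\Lambda\phi=\kappa\phi$ against $\phi^3$. This gives
$$\lambda_2\langle f^2\rangle\le\langle|\nabla f|^2\rangle=\tfrac43\kappa\langle\phi^4\rangle=\tfrac43\kappa\,(1+\langle f^2\rangle).$$
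If $\lambda_2\ge5\kappa$, then $\langle f^2\rangle\le4/11$ and $3\langle f\psi\rangle\le\frac98\langle f^2\rangle$. Hence
$$\lambda_2\ge5\kappa\quad\Longrightarrow\quad g\ge\tfrac{31}{22}>\tfrac{57}{52}. \tag{3.9}$$

Consider the odd test function equal to $\ln(1+\xi_1/s)$ for $\xi_1>0$. Since $\beta_s\le s+\xi_1$ there, its Dirichlet integral is at most $2\ln(1+1/s)$. Its squared $L^2$ norm is at least $\frac12\ln^2(1+1/(2s))$. So $\kappa\to0$ as $s\to0$, and (3.9) applies for small $s$. The intermediate value theorem provides $s\in(0,1)$ with $g=57/52$.

Dilate this domain so that $\kappa=25/8$. Since $\pi^2/4<25/8$, the dilation shrinks the domain, and its area stays below $2$. Finally, $\lambda_2>\kappa>3$. $\square$

**Remark.** By (3.9), every domain satisfying (H) and (3.1) has $1+\lambda_2<16.7$. The strong stable eigenvalue of $F$ at the origin is $-17.12\ldots$. Thus a fast mode decays more slowly than one of the Lorenz modes, and the slow modes cannot span a normally attracting three dimensional manifold. Our argument needs only the gap between the fast modes and $E^c$, which Lemma 3.1 supplies.

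### 3.5 Statement of the Main Theorem

**Theorem 3.7 (Main Theorem).** *Let $\Omega$ be the hexagon of Lemma 3.6, or any other domain satisfying (H) with $\kappa=25/8$ and $g=57/52$. There are $b_0,\sigma>0$ such that the following holds for all $(b,c)$ in the open set (1.2). The semiflow of (1.1) on $H^1(\Omega)$ modulo phase has an open set $\mathcal U$ and a compact invariant set $\mathcal A\subset\mathcal U$ that attracts $\mathcal U$, with these properties.*

1. *The set $\mathcal A$ is singular hyperbolic.*
2. *Every solution starting in $\mathcal U$ has top Lyapunov exponent at least $\sigma$. The topological entropy on $\mathcal A$ is at least $\sigma$.*
3. *The set $\mathcal A$ lies in a finite dimensional, locally invariant, exponentially attracting $C^{1+\alpha}$ manifold $\mathcal M$. It carries finitely many ergodic SRB measures, whose basins cover Lebesgue almost all of $\mathcal M\cap\mathcal U$.*
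4. *As $b\to\infty$, in the coordinates $(u,W)$ of Lemma 2.2, $\mathcal A$ converges to $\mathcal L\times\{0\}$ in the Hausdorff metric. All the SRB measures converge weakly to $\nu_L\otimes\delta_0$.*
5. *For each $\eta>0$ and all sufficiently large $b$, Lebesgue almost every point $w$ of every slice $\mathcal U\cap\{W=W_0\}$ satisfies $\limsup_{t\to\infty}d(\mathbf e_t(w),\nu_L)\le\eta$.*

*Proof.* The sets $\mathcal U$ and $\mathcal A$ were constructed in Section 3.2. Parts 1 and 2 follow from Proposition 3.3 and (3.6), with $\sigma=T^{-1}\ln2$.

For part 3 we use Araújo's theorem [Ar]: a singular hyperbolic attracting set of a $C^{1+\alpha}$ vector field on a finite dimensional manifold carries finitely many ergodic physical SRB measures, and their basins cover almost all of its basin of attraction. It applies to the flow on $\mathcal M$ by Theorem 2.5 and Proposition 3.3.

Part 5 follows from Proposition 3.5 and Fubini's theorem.

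For part 4, note that the basin of each SRB measure has positive volume in $\mathcal M\cap\mathcal U$. It therefore meets some admissible disk in a set of positive area. By Proposition 3.5, the $u$-marginal of the measure is within $2\eta$ of $\nu_L$ for small $\epsilon$. Since $\|W\|<\sqrt\epsilon$ on $\mathcal A$, the measures converge to $\nu_L\otimes\delta_0$. As $\nu_L$ has full support, every point of $\mathcal L\times\{0\}$ is within $o(1)$ of $\mathcal A$, uniformly by compactness. The converse holds because $\mathcal A\subset\mathcal U$. $\square$

**Remark.** For (1.1) itself, the attractor is the union of the phase circles over $\mathcal A$, and it attracts an open subset of $H^1(\Omega)$. On it,
$$|A|^2=1+2b^{-1}x(t)\phi+O(b^{-2})\quad\text{in }L^2,$$
where $x$ is a constant multiple of the Lorenz variable $X$. The two wings of the Lorenz attractor correspond to an excess of intensity in the two halves of the hexagon.

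**Remark.** We have not proved that $\mathcal A$ is transitive, or that its SRB measure is unique. The theorem also does not cover the interval. There $g=1$, and for $\kappa>3$ the field $F$ is a Lorenz system with geometric parameter $2/(\kappa-3)$ and Prandtl number $(\kappa+5)/(\kappa-3)$. This family passes through $(8/3,\,35/3)$ but misses the pair $(8/3,\,10)$ of Tucker's theorem.
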